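\documentclass{article}
\usepackage[title]{appendix}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title{Transience of the planar loop contracting random walk\\
and the geometry of minimal spanning arborescences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimal spanning arborescence with independent exponential
weights, and the loop contracting random walk that generates its branches.
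We prove that this walk is transient on $\Z^2$, as Ray and Sen predicted from
simulations, although simple random walk is recurrent there. The probability
of ever visiting a given vertex decays as a power of its distance, and the
planar arborescence is a single tree with one end. For $d\ge3$ we identify the
arborescence of $\Z^d$, after contraction of certain finite clusters, with a
wired uniform spanning forest. All its trees have one end, and there are
infinitely many of them when $d\ge5$. The proofs use a zero-temperature form
of the time-reversal invariance of Dirichlet and hypergeometric environments
\cite{Sab11,OS}.
\end{abstract}

\section{Introduction}

The infinite-volume geometry of uniform spanning trees has a well developed
theory \cite{Pem,BLPS,LMS}, and so does that of minimal spanning trees
\cite{LPS}. Much less is known about the minimal spanning arborescence (MSA),
in which the two orientations of an edge carry independent weights. The greedy
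algorithms of the undirected problem do not apply. They are replaced by the
algorithm of Chu and Liu, Edmonds and Bock \cite{CL,Edm,Bock}, which
repeatedly contracts cycles.

Ray and Sen \cite{RS} initiated the study of the MSA on infinite graphs. For
exponential weights they described its branches by the \emph{loop contracting
random walk} (LCRW). They showed that transience of this walk gives an
infinite-volume limit, and proved transience on a class of transient trees.
Assuming transience, they also proved that on nonamenable unimodular graphs
the limit has infinitely many trees, each with one end. The subsequent papers
\cite{BR,BFK} treat the complete graph. In \cite[Section 7]{RS} transience is
conjectured for transient vertex-transitive graphs, and simulations lead the
authors to predict it on $\Z^2$ as well. The planar prediction is of a
different nature, since a comparison with simple random walk cannot give it.

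We prove the planar prediction, with polynomial bounds, and we describe the
trees of the MSA of $\Z^d$. The starting point is that $-\varepsilon\log\Gamma$
converges in law to a standard exponential variable when $\Gamma$ has the
Gamma$(\varepsilon)$ law and $\varepsilon\to0$. The model is therefore a
zero-temperature limit of a Dirichlet environment. With divergence-free
weights, such environments are statistically invariant under time reversal.
This was found by Sabot \cite{Sab11} (see also \cite{ST}) and extended to
hypergeometric environments by Orenshtein and Sabot \cite{OS}. In
\cite{Sab11,OS} it is combined with flows of finite energy to prove transience
for $d\ge3$.

We show that the invariance survives at zero temperature, and use it to reduce
transience to a bound on effective resistance. The resistance is now that of
the random network left by the contractions. This network is transient even in
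the plane, because contracted cycles surround a typical vertex at a positive
proportion of all scales.

\section{Statement of the results}

\subsection{The model}

Let $\cG=(V,E)$ be obtained from a connected, locally finite graph by giving
each edge both orientations. Multiple edges are allowed, and loops are
discarded. An edge $e\in E$ has tail $\underline e$, head $\overline e$ and
reversal $\check e$. For $A\subset V$, let $\partial A$ be the set of edges
with tail in $A$ and head outside $A$, and put $\deg x=|\partial\{x\}|$.
The weights $(w_e)_{e\in E}$ are independent exponential variables of mean one.

An \emph{arborescence} of a finite set $\Lambda\subsetneq V$ is a choice of one
edge out of each vertex of $\Lambda$, with no directed cycle. Let $T_\Lambda$
be the arborescence of least total weight, and $M(\Lambda)$ its weight. If
a.s.\ the edge of $T_\Lambda$ at each vertex is the same for all large enough
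$\Lambda$, the limit $T$ is called the \emph{wired MSA}.

The state of the LCRW from $x$ is a sequence $(C_0,\dots,C_k)$ of disjoint
finite sets, initially $(\{x\})$. At each step an edge is chosen uniformly in
$\partial C_k$. If its head $v$ belongs to none of the sets, then $\{v\}$ is
appended, and we say that the walk \emph{visits} $v$. If $v\in C_i$, then
$C_i,\dots,C_k$ are replaced by their union. The walk is \emph{transient} if
each $C_i$ is eventually defined and constant. We write $C(x)$ for the
increasing limit of $C_0$.

\subsection{Transience on $\Z^2$}

Let $|\cdot|$ be the Euclidean norm and $B(z,r)=\{y\in\Z^2:|y-z|\le r\}$.

\begin{thm}\label{thm:plane}
The LCRW on $\Z^2$ is a.s.\ transient. There are $\delta>0$ and $c'<\infty$
such that, for all $y\ne0$ and $r\ge1$,
\[
\PP(\text{the walk from $0$ visits }y)\le c'|y|^{-\delta},
\qquad
\PP\big(C(0)\not\subset B(0,r)\big)\le c'r^{-\delta/2}.
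\]
The wired MSA of $\Z^2$ is a.s.\ a single tree with one end.
\end{thm}

\begin{rem}
During its whole life the walk thus visits on average $O(r^{2-\delta})$
vertices of $B(0,r)$. In this sense it is strictly superdiffusive.
\end{rem}

\subsection{Ends and number of trees in higher dimension}

Consider the following condition on an infinite graph: for some $c>0$,
\begin{equation}\label{eq:iso}
|\partial A|\ge c\Big(\sum_{x\in A}\deg x\Big)^{2/3}
\qquad\text{for all finite }A\subset V.
\end{equation}
It holds on $\Z^d$ for $d\ge3$, and on every transient vertex-transitive graph
(see \cite{LMS,LP}). A preliminary step in Section \ref{sec:high} shows that
under \eqref{eq:iso} the sets $C(x)$ form a partition $\cC$ of $V$ into finite
sets, and that $T$ exists. Let $\cG/\cC$ be the graph in which each part is
contracted to a vertex.

\begin{thm}\label{thm:high}
Assume \eqref{eq:iso}.
\begin{enumerate}
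\item Conditionally on $\cC$, the edges of $T$ between distinct parts form the
wired uniform spanning forest of $\cG/\cC$, oriented towards infinity.
\item Almost surely, every tree of $T$ has one end.
\item On $\Z^d$ with $d\ge5$, $T$ has a.s.\ infinitely many trees.
\end{enumerate}
\end{thm}

\begin{rem}
Part 3 is the analogue of Pemantle's result for the uniform spanning forest
\cite{Pem}. We do not determine the number of trees for $d=3,4$. The
exponential law is essential in Section \ref{sec:tools}, and we make no claim
for other laws.
\end{rem}

Below, $c$ and $c'$ denote positive finite constants that may change from line
to line.

\section{General graphs}

The proofs use several contractions of the original graph, some of them
finite, so we set up the algorithm in general. The facts in Section
\ref{sec:clusters} are known; see \cite{Edm,Ful} and \cite{RS}.

\subsection{Clusters}\label{sec:clusters}

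Fix a finite set $\Lambda$ and start from its partition into singletons. When a
block $C\neq V$ is created, each $e\in\partial C$ has the \emph{reduced weight}
\[
w_e-\sum_{C'\subsetneq C,\ C'\ni\underline e}\gamma_{C'},
\]
where the sum is over earlier blocks. The least reduced weight is the
\emph{depth} $\gamma_C\ge 0$ of $C$. The a.s.\ unique edge attaining it is the
\emph{arrow} of $C$. Whenever the arrows of some current blocks form a directed
cycle, replace these blocks by their union. Stop when no cycle remains. If
$\cG$ is finite we allow $\Lambda=V$, and the last block is then $V$.

Distinct cycles are disjoint, and merging one does not affect another. Hence
the blocks created, their depths and their arrows do not depend on the order of
the merges. A \emph{cluster} is a block created for some $\Lambda$, and $\cL$
is the family of all clusters. By the \emph{weights of} a set we mean those of
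the edges with tail in that set. We use three properties.

\begin{itemize}
\item[(C1)] Clusters are connected, and any two are nested or disjoint. The
blocks created for $\Lambda$ are the clusters contained in $\Lambda$. The event
$\{C\in\cL\}$, and on it the depth and arrow of $C$, depend only on the weights
of $C$.

\item[(C2)] For $\Lambda\ne V$, let $\cC_\Lambda$ be the final partition,
$C_\Lambda(x)$ the block containing $x$, and $F_\Lambda$ the set of arrows of
its blocks. Then $T_\Lambda$ consists of $F_\Lambda$ and, in each
$C\in\cC_\Lambda$, a spanning tree directed to the tail of the arrow of $C$.
This tree depends only on the weights of $C$. Moreover
\[
M(\Lambda)=\sum_{C\in\cL,\ C\subset\Lambda}\gamma_C .
\]

\item[(C3)] Condition on $A\in\cL$, and on the depths and arrows of the
clusters strictly inside $A$. By lack of memory, the reduced weights on
$\partial A$ and the weights of $V\setminus A$ are independent standard
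exponentials. With these weights, the clusters of $\cG/A$ are the clusters of
$\cG$ that contain $A$ or are disjoint from it, with the same depths.
\end{itemize}

\subsection{The walk and its basins}

We construct the LCRW from the weights by always choosing the arrow of $C_k$.
By (C3) this gives the right law. The sets $C_i$ are then clusters, and the
successive values of $C_0$ are the clusters containing $x$.

Suppose that every vertex lies in finitely many clusters. Then $C(x)$ is the
maximal cluster containing $x$, and these sets partition $V$. Induction on $i$
shows that the walk is transient. By (C2), $T$ exists and agrees with
$T_\Lambda$ at $x$ as soon as $C(x)\subset\Lambda$.

Let $v_0=x,v_1,\dots$ be the distinct vertices visited by the walk, in order.
Let $t_\Lambda(x)$ be the first of them outside $\Lambda$, and $K_\Lambda(x)$
the set of the earlier ones. Every initial segment of $(v_i)$ is a connected
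set. When the walk leaves $\Lambda$, its blocks are joined by arrows leading
out of $\Lambda$, so they enter no later cycle inside $\Lambda$. Therefore
$K_\Lambda(x)$ is the union of the blocks of $\cC_\Lambda$ on the path of
$F_\Lambda$ from $x$, and this path ends at $t_\Lambda(x)$.

A walk reads only the weights of the vertices it has visited. This gives a
\emph{sampling principle}. After finitely many stopped walks have revealed the
weights of a set $U$, the other weights are still independent exponentials. A
further walk, until it enters $U$, has the law of an independent LCRW.

A finite set $U$ is a \emph{basin with outlet} $t\notin U$ if $t_U(x)=t$ for
all $x\in U$. This property depends only on the weights of $U$. The set
$\overline U=U\cup\{t\}$ is connected. For example, $K_\Lambda(x)$ is a basin
with outlet $t_\Lambda(x)$.

\begin{lem}\label{lem:basin}
Let $U$ and $U'$ be disjoint basins, with outlets $t$ and $t'$.
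\begin{enumerate}
\item If $t'\in\overline U$ and $t\notin U'$, then $U\cup U'$ is a basin with
outlet $t$.
\item A walk that enters $U$ before visiting $t$ goes on to visit $t$, and in
between it visits only vertices of $U$.
\item If $t'\in U$ and $t\in U'$, then $K_U(t')\cup K_{U'}(t)$ is a cluster.
\end{enumerate}
\end{lem}

\begin{proof}
Run the algorithm separately in $U$ and in $U'$. In case 1 all paths of arrows
lead to $t$, so no cycle remains. In case 3 the paths from $t'$ and from $t$
form a cycle. For part 2, apply part 1 with $U'$ the set visited before the
entrance into $U$.
\end{proof}

\section{Main tools}\label{sec:tools}

\subsection{Green function identity}

Fix a finite set $\Lambda\subsetneq V$. Contract each block of $\cC_\Lambda$
and give each undirected edge unit conductance. Let $G_\Lambda$ be the inverse
of the Laplacian of this network, with zero boundary condition outside
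$\Lambda$. We regard it as a symmetric function on $V\times V$ that is constant
on blocks and vanishes outside $\Lambda\times\Lambda$. Write
\[
\cE(\varphi,\psi)=\tfrac12\sum_{e\in E}
\big(\varphi(\overline e)-\varphi(\underline e)\big)
\big(\psi(\overline e)-\psi(\underline e)\big),
\qquad \cE(\varphi)=\cE(\varphi,\varphi).
\]
If $\psi$ is constant on blocks and vanishes outside $\Lambda$, then
\begin{equation}\label{eq:repro}
\cE\big(G_\Lambda(x,\cdot),\psi\big)=\psi(x).
\end{equation}
For a finite nonempty set $A\ne V$, put
\[
q(A)=\frac{\PP(A\in\cL)}{|\partial A|}=\E[\gamma_A;\,A\in\cL],
\]
where the second equality follows from (C3).

\begin{prop}\label{prop:green}
Given $\cC_\Lambda$, the arborescence $F_\Lambda$ of the contracted graph is
uniformly distributed. Moreover, for $y\in A\subset\Lambda$ and $x\in\Lambda$,
\begin{equation}\label{eq:green}
\E\big[G_\Lambda(x,y);\,C_\Lambda(y)=A\big]
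=q(A)\,\PP\big(t_{\Lambda\setminus A}(x)\in A\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\cP$ be a partition of $\Lambda$, and $F$ an arborescence of the graph
with its blocks contracted. The event $\{\cC_\Lambda=\cP,F_\Lambda=F\}$ says
that each block of $\cP$ is a cluster with the arrow prescribed by $F$. These
conditions are independent by (C1), and each arrow is uniform by (C3). Hence
\begin{equation}\label{eq:law}
\PP(\cC_\Lambda=\cP,\ F_\Lambda=F)=\prod_{C\in\cP}q(C),
\end{equation}
which does not depend on $F$.

Let $\tau(\cP)$ be the number of possible $F$, and let $G^{\cP}$ be the Green
function associated with $\cP$. Suppose $y\in A\in\cP$. By Cramer's rule and
the all-minors matrix-tree theorem \cite{Cha}, $\tau(\cP)G^{\cP}(x,y)$ counts
the acyclic choices of one outgoing edge for each block of
$\cP\setminus\{A\}$ in which the path from $x$ ends in $A$. Multiply by
$\prod_{C\in\cP}q(C)$, sum over $\cP\ni A$, and apply \eqref{eq:law} to
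$\Lambda\setminus A$.
\end{proof}

The probability in \eqref{eq:green} is that of entering $A$ before leaving
$\Lambda$. The cases $A=\{y\}$ and $x=y$ give
\begin{align}
\PP\big(y\in K_\Lambda(x)\big)&\le\deg(y)\,\E\,G_\Lambda(x,y),\label{eq:hit}\\
\E\big[G_\Lambda(x,x);\,C_\Lambda(x)=A\big]&=q(A)
\qquad(x\in A\subset\Lambda).\label{eq:diag}
\end{align}

\subsection{Time reversal at zero temperature}

In this subsection $\cG$ is finite. For distinct vertices $x$ and $y$, define
the \emph{barrier}
\[
h(x,y)=\sum_{C\in\cL:\ x\in C,\ y\notin C}\gamma_C
=M(V\setminus\{y\})-M(V\setminus\{x,y\}).
\]

\begin{lem}\label{lem:reversal}
The barriers $h(x,y)$ and $h(y,x)$ have the same law.
\end{lem}

This is our counterpart of the time-reversal statements in
\cite[Section 4.3]{OS}. For Dirichlet environments, an identity for the hitting
probabilities between two vertices is due to Perrel and Sabot \cite{PS}. The
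potential $u$ below is the Freidlin--Wentzell quasi-potential \cite{FW}, which
also appears in the balancing of weighted directed graphs \cite{SS}.

\begin{proof}
Put $I=V\setminus\{x,y\}$. For positive rates $\lambda=(\lambda_e)$, let
$\lambda(v)=\sum_{\underline e=v}\lambda_e$, and let $Z_\lambda(\Lambda)$ be the
sum of $\prod\lambda_e$ over the arborescences of $\Lambda$. By the matrix-tree
theorem this is a principal minor of the directed Laplacian. Taking a Schur
complement gives
\begin{equation}\label{eq:J}
J_\lambda(x,y):=\frac{Z_\lambda(V\setminus\{y\})}{Z_\lambda(I)}
=\sum_{(e_1,\dots,e_k)}\lambda_{e_1}\prod_{i=2}^k
\frac{\lambda_{e_i}}{\lambda(\underline{e_i})}.
\end{equation}
The sum is over the directed paths from $x$ to $y$, not necessarily simple,
whose inner vertices lie in $I$.

Glue $x$ and $y$ together. Let $m_\lambda$ be the invariant measure of the
continuous-time chain with rates $\lambda$ on the glued graph, normalized by
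$m_\lambda(x)=m_\lambda(y)=1$. For $e\in E$ define the reversed rate
\[
\check\lambda_{\check e}=m_\lambda(\underline e)\,\lambda_e/m_\lambda(\overline e).
\]
Invariance gives $\check\lambda(v)=\lambda(v)$ for $v\in I$, and
$\check\lambda(x)+\check\lambda(y)=\lambda(x)+\lambda(y)$. From this, and by
reversing the paths in \eqref{eq:J}, we get
\begin{equation}\label{eq:rev}
m_{\check\lambda}=m_\lambda,\qquad J_{\check\lambda}(y,x)=J_\lambda(x,y).
\end{equation}

Now fix any $w\in[0,\infty)^E$, take $\lambda_e=\exp(-\beta w_e)$, and let
$\beta\to\infty$. Write $\asymp$ for equality up to bounded factors. By the
Markov chain tree theorem, $m_\lambda(v)$ is a ratio of two sums over rooted
spanning trees of the glued graph. So $m_\lambda(v)\asymp\exp(-\beta u_w(v))$,
where $u_w(v)$ is a difference of two minimal tree weights. Likewise
$J_\lambda(x,y)\asymp\exp(-\beta h_w(x,y))$. Define
\[
\Phi(w)_{\check e}=w_e+u_w(\underline e)-u_w(\overline e).
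\]
Then $\check\lambda\asymp\exp(-\beta\Phi(w))$. Since $\check\lambda$ stays
bounded, $\Phi(w)\in[0,\infty)^E$. Both $m$ and $J$ are ratios of polynomials
with nonnegative coefficients, so they change by bounded factors when the rates
do. Thus \eqref{eq:rev} gives
\[
u_{\Phi(w)}=u_w,\qquad h_{\Phi(w)}(y,x)=h_w(x,y).
\]
The first identity shows that $\Phi$ is an involution.

It remains to check that $\Phi$ preserves the law of $w$. Up to a null set, the
orthant is a finite disjoint union of open cones, on each of which $\Phi$ is
linear with an integer matrix. As $\Phi$ is injective, each determinant has
modulus at least one. Hence $\mathrm{Leb}(\Phi(X))\ge\mathrm{Leb}(X)$ for every
Borel set $X$, and applying this to $\Phi(X)$ gives equality. Finally, each
vertex has equal in-degree and out-degree, so $\sum_e\Phi(w)_e=\sum_ew_e$. The
density $\exp(-\sum_ew_e)$ is therefore preserved.
\end{proof}

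\subsection{From resistance to the size of clusters}

\begin{prop}\label{prop:size}
Let $x\in\Lambda\subsetneq V$ with $\Lambda$ finite, and let $x\in B\subset V$.
Then
\[
\PP\big(C_\Lambda(x)\not\subset B\big)^2
\le2\deg(x)\,\E\big[G_\Lambda(x,x);\,C_\Lambda(x)\not\subset B\big].
\]
\end{prop}

\begin{proof}
Let $\cH$ be the finite graph obtained by contracting $V\setminus\Lambda$ to a
vertex $\dagger$. Its clusters avoiding $\dagger$ are the clusters of $\cG$
inside $\Lambda$. Put $\eta=h_{\cH}(\dagger,x)$,
$D=\{C_\Lambda(x)\not\subset B\}$ and $p=\PP(D)$. By Lemma \ref{lem:reversal},
$\eta$ has the law of $h_{\cH}(x,\dagger)\ge\gamma_{\{x\}}$. So
$\PP(\eta\le s)\le s\deg x$, and
\begin{equation}\label{eq:lower}
\E[\eta;D]\ge\int_0^\infty(p-s\deg x)_+\,ds=\frac{p^2}{2\deg x}.
\end{equation}

On $D$, let $S$ be the smallest cluster that contains $x$ and is not contained
in $B$. Fix $A\subset\Lambda$. The event $\{S=A\}$ is determined by the data
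conditioned on in (C3). Given this event, $\cH/A$ therefore carries independent
exponential weights. By (C1), a cluster of $\cH$ that contains $\dagger$ but
not $x$ is disjoint from $A$. Hence, on $\{S=A\}$,
\[
\eta=h_{\cH/A}(\dagger,A),\qquad
\sum_{C\in\cL:\ A\subset C\subset\Lambda}\gamma_C=h_{\cH/A}(A,\dagger).
\]
Lemma \ref{lem:reversal}, applied in $\cH/A$, shows that these two variables
have the same conditional mean. Summing over $A$ and using \eqref{eq:diag}, we
obtain
\[
\E[\eta;D]=\sum_{C:\ x\in C\subset\Lambda,\ C\not\subset B}q(C)
=\E[G_\Lambda(x,x);D].
\]
Together with \eqref{eq:lower}, this proves the claim.
\end{proof}

\section{Planar clusters contain circuits at every scale}

In this section $\cG=\Z^2$. Our goal is the following estimate of
Russo--Seymour--Welsh type.

\begin{prop}\label{prop:ring}
There is $c>0$ such that, for all large integers $r$, the following event has
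probability at least $c$. Some cluster contained in
$\{y:3r\le|y|_\infty\le9r\}$ contains a closed lattice path with nonzero
winding number around $0$.
\end{prop}

The walk has memory, so we cannot steer it forwards by the Markov property. We
build its route backwards, attaching new walks to a basin. This parallels the
use of Wilson's algorithm \cite{Wil} in an arbitrary order.

Write $K^\rho(z)=K_{B(z,\rho)}(z)$, $K^\rho=K^\rho(0)$ and
$t^\rho=t_{B(0,\rho)}(0)$. Let $R$ be the rotation by a right angle. It
preserves the law of $(K^\rho,t^\rho)$. The \emph{displacement} of a lattice
path is its last vertex minus its first. If lattice paths $Q$ and $P$ have
displacements $a$ and $b$, then
\begin{equation}\label{eq:mink}
\#\{v-v':v\in Q,\ v'\in P\}=\#(Q-P)\ge|\det(a,b)|.
\end{equation}
This is proved in Appendix \ref{app}. Fix $\theta=10^{-4}$.

\subsection{Attaching one walk}

\begin{lem}\label{lem:cross}
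There is $c>0$ such that, for all large $\rho$ and every unit vector $n$, with
probability at least $c$ the set $K^\rho$ contains a point $y$ with
$|y\cdot n|\ge\theta\rho$ and $|y\cdot Rn|\ge\theta\rho$.
\end{lem}

\begin{proof}
Put $\xi(y)=y\cdot n$ and $\zeta(y)=y\cdot Rn$. Let
$X=\{\min(|\xi|,|\zeta|)<\theta\rho\}$, a cross invariant under $R$. We may
assume $\PP(K^\rho\subset X)\ge1/2$. The set $K^\rho$ is connected and reaches
distance $\rho-1$. By rotation invariance, with probability at least $1/8$ it
therefore contains a path $P$, of displacement $b$, such that
\[
\rho/4-1\le\xi\le\rho/2+1\ \text{ and }\ |\zeta|<\theta\rho\ \text{ on }P,
\qquad \xi(b)\ge\rho/4 .
\]

Let $\sigma=\rho/100$, and take $(K^\sigma,t^\sigma)$ from an independent family
of weights. With probability at least $1/4$ we have $\zeta(t^\sigma)\ge\sigma/2$.
In that case $K^\sigma$ contains a path $Q$ from $0$ on which
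$\zeta\le\sigma/4+1$, whose displacement $a$ satisfies $\zeta(a)\ge\sigma/4$ and
$|\xi(a)|\le\sigma$. When both paths exist,
\[
|\det(a,b)|\ge\rho\sigma/16-2\theta\rho\sigma\ge\rho\sigma/20 .
\]
Every $z\in P-Q$ lies in $B(0,2\rho/3)$, and $z+K^\sigma$ meets $K^\rho$.
Moreover
\[
\xi(z+t^\sigma)\ge\rho/4-2\sigma-2\ge\theta\rho,\qquad
\zeta(z+t^\sigma)\ge\sigma/4-\theta\rho-1\ge\theta\rho .
\]
By \eqref{eq:mink} there are at least $c\rho^2$ such points $z$.

Return to a single family of weights. Choose $z$ uniformly in $B(0,2\rho/3)$,
reveal the basin $U=K^\sigma(z)$ with its outlet $t$, and then run the walk
from $0$. By the sampling principle and the count above, with probability at
least $c$ we have $t\notin X$ and the walk enters $U$ before leaving
$B(0,\rho)$. Since $\overline U\subset B(0,\rho)$, Lemma \ref{lem:basin}(2)
then gives $t\in K^\rho$.
\end{proof}

\begin{lem}\label{lem:step}
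There is $c>0$ such that the following holds for all large $\rho$ and every
unit vector $n$. If $Q\subset B(p,\theta\rho/4)$ is a lattice path whose
displacement $a$ satisfies $|a|\ge\theta\rho/8$, then
\[
\sum_{z\in B(p,2\rho):\ (z-p)\cdot n\ge\theta\rho/4}
\PP\big(K^\rho(z)\cap Q\ne\emptyset\big)\ge c\rho^2 .
\]
\end{lem}

\begin{proof}
On the event of Lemma \ref{lem:cross}, $K^\rho$ contains a path inside
$B(y,\theta\rho/2)$ whose displacement $b$ satisfies $|b|\ge\theta\rho/4$. We
have $|\det(a,b)|+|\det(a,Rb)|\ge|a||b|$. So among the four rotations of this
path, two opposite ones have a determinant with $a$ of modulus at least
$\theta^2\rho^2/64$. Since $|R^jy\cdot n|\ge\theta\rho$ for every $j$, one of
these two lies in the half-plane $\{v:v\cdot n\le-\theta\rho/2\}$.

By rotation invariance, with probability at least $c$ the set $K^\rho$ itself
contains a path $P$ with both properties. Each $z\in Q-P$ belongs to the range
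of summation, and $z+K^\rho$ meets $Q$. Apply \eqref{eq:mink} and take
expectations.
\end{proof}

\subsection{Following a curve}

Let $\pi:[0,\ell]\to\R^2$ be a polygonal curve of unit speed with
$|\pi(0)-\pi(\ell)|>2$. A walk \emph{follows $\pi$ at scale $r$} if there are
$N$ and $0=s_0\le s_1\le\dots\le s_N=\ell$ such that $|v_i-r\pi(s_i)|\le r$ for
all $i\le N$.

\begin{lem}\label{lem:follow}
There is $c=c(\pi)>0$ such that, for every large $r$, the walk from some
deterministic vertex follows $\pi$ at scale $r$ with probability at least $c$.
\end{lem}

\begin{proof}
Put $\kappa=2+16/\theta$, $\rho=r/(\kappa+2)$ and
$m=\lceil8\ell(\kappa+2)/\theta\rceil$. The points $p_j=r\pi(\ell-j\ell/m)$,
$0\le j\le m$, run backwards along the curve, and
$|p_j-p_{j-1}|\le\theta\rho/8$. Let $z_0$ be a vertex nearest to $p_0$. For
$j\ge1$ choose $z_j$ uniformly in $B(p_j,\kappa\rho)$, independently of
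everything else.

Start from the basin $U_0=K^\rho(z_0)$, with outlet $t$. At step $j$, run the
walk from $z_j$ until it reaches $\overline U_{j-1}$ or leaves $B(z_j,\rho)$.
The step \emph{succeeds} if the walk stops in $\overline U_{j-1}$. In that case
add to $U_{j-1}$ the vertices visited before stopping, and call the result
$U_j$. By Lemma \ref{lem:basin}(1), $U_j$ is a basin with outlet $t$. Also
$z_j\in\overline U_j$.

Suppose that the first $j-1$ steps succeeded. The set $\overline U_{j-1}$ is
connected, contains $p=z_{j-1}$, and has diameter at least $\rho$. It therefore
contains a path $Q$ as in Lemma \ref{lem:step}. Let $n$ point from $p$ to
$p_j$, and put $L=|p-p_j|\le\kappa\rho+\theta\rho/8$. Every $z$ in the sum of
that lemma lies in $B(p_j,\kappa\rho)$. This is clear if
$L\le(\kappa-2)\rho$. Otherwise $L\ge16\rho/\theta$, and
\[
|z-p_j|^2\le L^2-L\theta\rho/2+4\rho^2\le(L-\theta\rho/8)^2\le(\kappa\rho)^2 .
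\]
By the sampling principle, step $j$ succeeds with conditional probability at
least $c$. So all steps succeed with probability at least $c^m$, and $m$ does
not depend on $r$.

On this event, give $v\in\overline U_m$ the index
$j(v)=\min\{j:v\in\overline U_j\}$. Then $|v-p_{j(v)}|\le r$. By Lemma
\ref{lem:basin}(2), the walk from $z_m$ stays in $U_m$ until it visits $t$, and
the indices of the vertices it visits do not increase. Taking $s_0=0$ and
$s_i=\ell-j(v_i)\ell/m$ for $i\ge1$ shows that it follows $\pi$. Since $z_m$ is
independent of the weights, some deterministic value of $z_m$ has the required
property.
\end{proof}

\subsection{Closing the circuit}

\begin{proof}[Proof of Proposition \ref{prop:ring}]
Let $\pi_1$ be the segment from $(-8,-4)$ to $(8,-4)$. Let $\pi_2$ be the
polygonal curve through $(4,-8)$, $(4,4)$, $(-4,4)$ and $(-4,-8)$, in this
order. Let $W_i$ be the set of vertices within $\ell^\infty$ distance $r$ of
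$r\pi_i$. Both tubes lie in the annulus of the statement. Their intersection
consists of two squares $D_\pm$ of side $2r$, centred at $(\pm4r,-4r)$.

Take two independent families of weights $w^1,w^2$, and starting points
$z_1,z_2$ given by Lemma \ref{lem:follow} for $\pi_1,\pi_2$. With superscripts
indicating the weights used, define
\[
A=K^{w^1}_{W_1\cap\{y_1<0\}}(z_1),\qquad
U_2=K^{w^2}_{W_2\setminus A}(z_2),\qquad
U_1=K^{w^1}_{W_1\setminus U_2}(z_1).
\]
Let $w$ equal $w^2$ on the edges with tail in $U_2$, and $w^1$ on all other
edges. Revealing first $A$, then $U_2$, and then the rest shows that $w$ is a
family of independent exponentials. The sets $U_1\supset A$ and $U_2$ are
disjoint basins for $w$. Call their outlets $t_1$ and $t_2$.

With probability at least $c$, for both $i=1,2$ the walk from $z_i$ in the
weights $w^i$ follows $\pi_i$. Assume this. Then $A$ contains a horizontal
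crossing of $D_-$, while the second walk crosses $D_-$ vertically before it
leaves $W_2$. So $t_2\in A\cap D_-$. It follows that $U_2$ contains a vertical
crossing of $D_+$. The first walk crosses $D_+$ horizontally, so it enters
$U_2$ while following $\pi_1$. Since $A\cap U_2=\emptyset$, this happens after
it has reached the line $y_1=0$. From then on, monotonicity of $(s_i)$ keeps it
in $\{y_1\ge-2r\}$. Hence $t_1\in U_2\cap D_+$.

By Lemma \ref{lem:basin}(3), $K_{U_1}(t_2)\cup K_{U_2}(t_1)$ is a cluster for
$w$. It contains a path in $W_1$ from $t_2$ to $t_1$, and a path in $W_2$ from
$t_1$ to $t_2$. The first passes below the origin and the second above it, so
together they wind once around the origin.
\end{proof}

\section{Proof of transience in the plane}

Fix a large integer $r_0$. For a vertex $x$, consider the events of Proposition
\ref{prop:ring} translated to $x$, at the scales $r_k=4^kr_0$. Their annuli are
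disjoint, so they are independent by (C1). Call $x$ \emph{$s$-exposed} if none
of those with $13r_k\le s$ occurs. There is $\delta\in(0,1)$ such that
\begin{equation}\label{eq:exposed}
\PP(x\text{ is $s$-exposed})\le c'(1+s_+)^{-\delta}\qquad(s\in\R).
\end{equation}
If $x$ is not $s$-exposed, some cluster inside $B(x,s)$ contains a circuit
surrounding $x$ and its neighbours.

\begin{lem}\label{lem:decay}
For all $n\ge1$ and $r\ge0$, with $\Lambda=B(0,n)$,
\[
\E\Big[\max_{|y|\ge r}G_\Lambda(0,y)\Big]\le c'(1+r)^{-\delta}.
\]
\end{lem}

\begin{proof}
We use the length--area argument of extremal length. We may assume $r\le n$.
Let $\varphi=G_\Lambda(0,\cdot)$, and let $s=\varphi(y)$ be the maximum in the
statement, which we may assume positive. Put $\psi=\min(\varphi,s)$. By
\eqref{eq:repro},
\[
\cE(\psi)\le\cE(\varphi,\psi)=\psi(0)\le s .
\]

For $0<u<s$, the finite set $\{\varphi>u\}$ contains $0$ and $y$. It is
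connected, by the maximum principle and because clusters are connected. Its
outer edge boundary $\Pi_u$ is dual to a circuit surrounding $0$ and $y$. In the
rest of this proof edges are undirected, $|e|$ is the norm of the midpoint of
$e$, and $x_e$ is a fixed endpoint of $e$.

For each $e\in\Pi_u$, the dual circuit has diameter at least
$\max(r,|e|)\ge(r+|e|)/2$. This has two consequences. First, its length is at
least $c(1+r+\max_{e\in\Pi_u}|e|)$, so
\[
\sum_{e\in\Pi_u}\frac1{1+r+|e|}\ge c .
\]
Second, for $e\in\Pi_u$ the vertex $x_e$ is $d_e$-exposed, where
\[
d_e=\min\big((r+|e|)/4,\ n-|e|\big)-1 .
\]
Indeed, otherwise the dual circuit, which leaves the disc of radius $d_e$ about
$x_e$, would cross an edge inside a cluster contained in
$B(x_e,d_e)\subset\Lambda$. But $\varphi$ is constant on such a cluster.

Define $f_e=(1+r+|e|)^{-1}$ if $|e|\le n+1$ and $x_e$ is $d_e$-exposed, and
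$f_e=0$ otherwise. Integrating over $u$ and using Cauchy--Schwarz gives
\[
cs\le\int_0^s\sum_{e\in\Pi_u}f_e\,du
\le\sum_ef_e\,|\psi(\overline e)-\psi(\underline e)|
\le\Big(s\sum_ef_e^2\Big)^{1/2}.
\]
Thus $s\le c'\sum_ef_e^2$. By \eqref{eq:exposed},
\[
\E\,s\le c'\sum_{k=0}^{n+1}\frac{1+k}{(1+r+k)^2}
\Big((1+r+k)^{-\delta}+(n+2-k)^{-\delta}\Big).
\]
The first term in the bracket contributes at most $c'(1+r)^{-\delta}$. For
$k\le n/2$ the second term is at most a constant times the first, because
$r\le n$. For $k>n/2$ its total contribution is at most
$c'n^{-\delta}\le c'(1+r)^{-\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
The bound on visits follows from \eqref{eq:hit} and Lemma \ref{lem:decay} by
letting $n\to\infty$. If $C_\Lambda(0)\not\subset B(0,r)$, then
$G_\Lambda(0,0)=G_\Lambda(0,y)$ for some $|y|>r$. So Proposition
\ref{prop:size} and Lemma \ref{lem:decay} give
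\[
\PP\big(C_\Lambda(0)\not\subset B(0,r)\big)^2\le c'r^{-\delta},
\]
uniformly in $n$. Letting $n\to\infty$ proves the second bound. By translation
invariance, a.s.\ every vertex lies in finitely many clusters. Hence the walk
is transient and $T$ exists.

By independence, infinitely many of the events at the scales $r_k$ around $0$
occur a.s. So every finite set is surrounded by a circuit, disjoint from it,
that lies in one maximal cluster. The forward paths of $T$ from two given
vertices are infinite, so both meet such a circuit. By (C2) both leave its
maximal cluster through the same arrow. Thus $T$ is connected.

If $T$ had more than one end, it would contain a doubly infinite directed path.
Let $x$ lie on this path. Take a circuit as above around $C(x)$, contained in a
maximal cluster $C'\ne C(x)$. The path meets $C'$, then $C(x)$, then $C'$
again. For large $\Lambda$ this gives a cycle in $F_\Lambda$, which is
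impossible.
\end{proof}

\section{Proof of the results in higher dimension}\label{sec:high}

Assume \eqref{eq:iso}. It implies the Sobolev inequality
$\|\varphi\|_6^2\le c'\cE(\varphi)$ for finitely supported $\varphi$: apply the
coarea form of \eqref{eq:iso} to $\varphi^4$ and use Cauchy--Schwarz. With
$\varphi=G_\Lambda(x,\cdot)$ and \eqref{eq:repro}, we get
\[
|C_\Lambda(x)|^{1/3}G_\Lambda(x,x)^2\le\|G_\Lambda(x,\cdot)\|_6^2
\le c'G_\Lambda(x,x).
\]
Hence
\begin{equation}\label{eq:sob}
G_\Lambda(x,x)\le c'|C_\Lambda(x)|^{-1/3},\qquad
\|G_\Lambda(x,\cdot)\|_6\le c' .
\end{equation}
Apply Proposition \ref{prop:size} with $B$ the ball of radius $r$ about $x$ in
the graph distance. This gives
$\PP(C_\Lambda(x)\not\subset B)\le c'\deg(x)r^{-1/3}$, uniformly in $\Lambda$.
So the sets $C(x)$ are finite, and $\cC$ and $T$ are defined. Let $F$ be the
set of arrows of the parts of $\cC$. These are the edges of $T$ between
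distinct parts.

\begin{proof}[Proof of Theorem \ref{thm:high}, part 1]
For distinct edges $e_1,\dots,e_k$ with tails in $\Lambda$, we have the
directed form of the transfer current formula \cite{BP}:
\begin{equation}\label{eq:det}
\PP(e_1,\dots,e_k\in F_\Lambda\mid\cC_\Lambda)=
\det\big[G_\Lambda(\underline{e_i},\underline{e_j})
-G_\Lambda(\overline{e_i},\underline{e_j})\big]_{i,j\le k}.
\end{equation}
Both sides vanish unless the $e_i$ leave distinct blocks. In that case, replace
the row of the Laplacian at the block of $\underline{e_i}$ by the contribution
of $e_i$ alone. The new determinant counts the arborescences containing all the
$e_i$. Multiplying the new matrix by the inverse of the Laplacian, and using the
uniformity in Proposition \ref{prop:green}, gives \eqref{eq:det}.

Fix the weights and let $\Lambda\uparrow V$ along any sequence. By
\eqref{eq:sob}, every subsequential pointwise limit of $G_\Lambda(x,\cdot)$
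lies in $\ell^6$, and so tends to zero at infinity. It is constant on the parts
of $\cC$, and its Laplacian on $\cG/\cC$ is the indicator of $C(x)$. By the
maximum principle there is only one such function. So $G_\Lambda$ converges to
a function $G$ that depends only on $\cC$.

If the sets $\Lambda$ are unions of parts of $\cC$, the determinants in
\eqref{eq:det} are the marginals of the wired uniform spanning trees along an
exhaustion of $\cG/\cC$, oriented to the boundary. The determinants built from
$G$ are therefore the marginals of the oriented wired uniform spanning forest
of $\cG/\cC$.

Now take a deterministic exhaustion. Multiply \eqref{eq:det} by a bounded
function of finitely many sets $C_\Lambda(x)$, and take expectations. These
sets and their arrows stabilize. By bounded convergence, the determinants built
from $G$ are also the marginals of $F$ given $\cC$.
\end{proof}

\begin{proof}[Proof of part 2]
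For an infinite network, let $\phi(s)$ be the infimum of $|\partial A|$ over
the nonempty finite sets $A$ of total degree at least $s$. Lyons, Morris and
Schramm \cite[Section 7]{LMS} proved that if $\phi(0)>0$ and
$\int_1^\infty\phi(s)^{-2}ds<\infty$, then every tree of the wired uniform
spanning forest has one end a.s.

Contraction preserves the boundary of a union of parts and does not increase
its total degree. So $\cG/\cC$ satisfies \eqref{eq:iso}, and the theorem
applies to $F$. The forest $T$ is obtained from $F$ by replacing each vertex by
a finite tree, which does not change the number of ends.
\end{proof}

\begin{proof}[Proof of part 3]
We use an infrared bound, in the spirit of \cite{FSS}. By \eqref{eq:green},
$\E\,G_\Lambda(x,y)$ increases to
\[
g(y-x)=\sum_{A\ni y}q(A)\,\PP(\text{the walk from $x$ enters }A).
\]
For finitely supported $f$, the quantity $\langle f,G_\Lambda f\rangle$ is the
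supremum of $2\langle f,\psi\rangle-\cE(\psi)$ over the functions $\psi$
allowed in \eqref{eq:repro}. It lies between $0$ and the same supremum over all
finitely supported $\psi$. The latter is $\langle f,G^0f\rangle$, where $G^0$
is the Green function of $\Z^d$.

Thus $g$ and $G^0-g$ are both positive definite. By Bochner's theorem, $g$ has
a Fourier transform satisfying
\[
0\le\hat g(k)\le\frac1{2\sum_{i=1}^d(1-\cos k_i)} .
\]
For $d\ge5$ the right side is square integrable, so $g\in\ell^2(\Z^d)$.

If $x$ and $y$ lie in the same tree, then for all large $\Lambda$ the walk from
$y$ enters $K_\Lambda(x)$ before leaving $\Lambda$. By the sampling principle
and \eqref{eq:hit},
\[
\PP(x\text{ and }y\text{ lie in the same tree})
\le(2d)^2\sum_zg(z-x)g(z-y).
\]
As $g\in\ell^2$, this tends to $0$ when $|x-y|\to\infty$. For each $k$, any $k$
sufficiently distant vertices therefore lie in distinct trees with probability
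as close to one as we wish. So $T$ has at least $k$ trees a.s.
\end{proof}

\begin{appendices}

\section{Differences of lattice paths}\label{app}

We prove \eqref{eq:mink}, a lattice form of a classical bound for the area of a
sum of two planar curves. We may assume $\det(a,b)\ne0$. Let $H=\Z a+\Z b$, a
subgroup of $\Z^2$ of index $|\det(a,b)|$.

For $z\in\Z^2$, the paths $Q$ and $P+z$ project to closed curves on the torus
$\R^2/H$. Their homology classes form a basis, so their intersection number is
$\pm1$ and they meet. Hence $Q$ meets $P+z+v$ for some $v\in H$. Two lattice
paths that meet share a vertex, so $z+v\in Q-P$. Thus $Q-P$ meets every coset
of $H$ in $\Z^2$. \qed

\end{appendices}

\end{document}
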